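\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\Sy}{\mathcal S}
\newcommand{\bu}{\mathbf u}
\newcommand{\pp}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Blowup for the Viscous Primitive Equations]
{Finite-time Blowup for the Unforced Viscous Primitive Equations without Thermal Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The three-dimensional viscous primitive equations of oceanic and atmospheric dynamics are globally well-posed as soon as the temperature diffuses, either horizontally or vertically. In this paper we show that global regularity fails when there is full viscosity but no thermal diffusion. Specifically, we consider a horizontally periodic channel with stress-free top and bottom, without rotation, external force or heat source. For arbitrary positive viscosities we construct $C^\infty$ initial data whose solution blows up in finite time. The velocity, the gradient of the horizontal velocity and the temperature remain bounded, while the $C^{1/2}$ and $H^2$ norms of the temperature become unbounded. The solution is two-dimensional, so the singularity has no counterpart in the two-dimensional viscous Boussinesq equations, which are globally regular.
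\end{abstract}

\maketitle

\section{Introduction}\label{S-1}

In the absence of forces and heat sources, the primitive equations for the velocity $(u,v,w)$, the pressure $p$ and the temperature $T$ read
\begin{align}
&u_t+uu_x+vu_y+wu_z+p_x-Rv=\nu_H\Delta_Hu+\nu_3u_{zz},\label{EQ-1}\\
&v_t+uv_x+vv_y+wv_z+p_y+Ru=\nu_H\Delta_Hv+\nu_3v_{zz},\\
&p_z+T=0,\\
&T_t+uT_x+vT_y+wT_z=\kappa_H\Delta_HT+\kappa_3T_{zz},\\
&u_x+v_y+w_z=0,\label{EQ-5}
\end{align}
where $\Delta_H=\pp_{xx}+\pp_{yy}$. We consider them in the channel $0\le z\le H$, with period $L$ in $x$ and $y$, and with
\begin{equation}\label{BC}
w=u_z=v_z=0\quad\text{at } z=0,H.
\end{equation}
With full viscosity and full diffusion, global regularity is due to Cao and Titi \cite{CT1} (see also \cite{KZ}). It persists with only vertical diffusion \cite{CT2,CLT1}, with only horizontal diffusion \cite{CLT2,WZ}, and in both cases also when $\nu_3=0$ \cite{CLT3,CLT4}; see the survey \cite{LT}. At the other extreme, Cao, Ibrahim, Nakanishi and Titi \cite{CINT} and Wong \cite{Wong} showed that smooth solutions of the inviscid equations can blow up (see also \cite{CIL}).

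These results leave open the case $\nu_H,\nu_3>0$, $\kappa_H=\kappa_3=0$. For this case, in two dimensions, a local theory and the stability of a stratified rest state were obtained recently in \cite{LWD,LW}. For large data one might expect global regularity. Indeed, the singularity of \cite{CINT} is isothermal and is removed by viscosity, and the two-dimensional Boussinesq equations with viscosity and no diffusion are globally regular \cite{Chae,HL}. We will show that the opposite is true: \emph{for $R=\kappa_H=\kappa_3=0$ and any $\nu_H,\nu_3>0$, there are $C^\infty$ initial data whose solution blows up in finite time.} The precise statement is Theorem \ref{main}.

The mechanism is the following. Despite the viscosity, $w$ is no smoother in $x$ than a vertical integral of $T$. A temperature filament of amplitude $a$ and thickness $\de$ that folds over therefore creates a gradient $w_x\sim a\de^{-1/2}$ on the whole vertical line through the fold. Most particles cross this moving line too quickly to be affected. However, in a non-monotone shear flow a particle at another height can travel with it. Near this particle the flow is strongly hyperbolic, and it turns a tiny smooth blob into a much thinner filament. We arrange that the new filament folds in its turn, and that its fold is again followed by a particle. This imposes finitely many conditions at each stage. A topological argument shows that one finite set of parameters suffices to meet them at all stages.

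The idea of an infinite sequence of layers, each amplified by the previous one, is due to C\'ordoba and Mart\'inez-Zoroa; see \cite{CMZ}, and \cite{ABC} for forces smooth in space and time. Passing through a sequence of exact solutions with convergent initial data follows the unforced constructions for the Euler and porous media equations \cite{OA,Zheng}. The amplification by a resonant fold, and the way in which it reproduces itself, are specific to the present problem. We also use a variant of the effective viscous flux (cf.\ \cite{Hoff,CT2}), regularity along a curve in the spirit of \cite{Chemin}, and the notion of a universal map \cite{Hol}.

In section \ref{S-2} we derive a reduced system and its stability estimates. In section \ref{S-3} we study a model equation for the motion near a resonant particle. Section \ref{S-4} defines the configurations on which the induction runs. In section \ref{S-5} we add a layer to a configuration, and in section \ref{S-6} we show that this produces a new one. The theorem is proved in section \ref{S-7}.

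\section{Derivation of a reduced system}\label{S-2}

From now on $R=\kappa_H=\kappa_3=0$. Rescaling $x,z,t$ and the unknowns, we may take $\nu_H=\nu_3=1$ and $H=\pi$. We consider solutions independent of $y$, with $v=0$ and $\int_0^\pi u\,dz=0$. We extend $u$ evenly and $w,T$ oddly to $2\pi$-periodic functions of $z$, which accounts for \eqref{BC}. All constructions below are made in $0<z<\pi$ and extended in this way.

Write $\bu=(u,w)=(\psi_z,-\psi_x)$ with $\psi$ odd, $\omega=u_z$, $\nabla=(\pp_x,\pp_z)$ and $\pp=(\pp_t,\nabla)$. The equations become
\begin{equation}\label{red}
\mathcal V(\psi):=\omega_t+\bu\cdot\nabla\omega-\Delta\omega=T_x,\qquad T_t+\bu\cdot\nabla T=0 .
\end{equation}
The letters $y,v,p$ are now free for other uses.

Let $\G$ be the inverse of $-\pp_z^2$ on functions with zero vertical mean, extended by zero to functions of $x$ alone. On odd functions its kernel is the Dirichlet Green function $G(z,z')>0$ of $(0,\pi)$. Since $\bu\cdot\nabla\omega=\pp_z(2w\omega-\pp_z(uw))$, we have
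\[
\psi_t-\Delta\psi=uw+2\pp_z\G(w\omega)-\pp_x\G T .
\]
Put $F=w+\G T$. The term $\pp_x^2\G T$ cancels from the equation for $F$, which is
\[
F_t-\Delta F=T-\G\,\nabla\cdot(\bu T)-\pp_x\big(uw+2\pp_z\G(w\omega)\big).
\]
Therefore $V=(u,F,\omega)$ and $T$ satisfy
\begin{equation}\label{sys}
V_t-\Delta V=\nabla\cdot\mathcal Q(V,T)+(0,T,0),\qquad T_t+uT_x+(F-\G T)T_z=0 .
\end{equation}
Here $\mathcal Q$ is a polynomial of degree two, built from products and from convolutions in $z$ with bounded kernels.

\begin{lemma}\label{local}
Smooth data generate a smooth local solution of \eqref{red}, which is unique among smooth solutions of \eqref{EQ-1}--\eqref{BC}. It can be continued as long as $\|V\|_{L^\infty}+\|T\|_{C^1}$ is bounded.
\end{lemma}

\begin{proof}
Existence and uniqueness follow from the usual $H^s$ and $L^2$ energy estimates, because the derivative lost in $w$ is absorbed by the viscosity. If $V,T$ are bounded, Duhamel's formula in \eqref{sys} gives $\|V(t)\|_{C^k}\le C+C\sup_{[0,t]}\|T\|_{C^k}$. If $\nabla T$ is also bounded, then $\bu$ is Lipschitz and the $C^k$ estimate for the transport equation is linear.
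\end{proof}

For our solutions $\int\|w_x\|_{L^\infty}dt$ will be far too large for a direct use of Gronwall's inequality. We measure $w_x$ along trajectories instead. A \emph{weight} is a Lipschitz function $\la\ge1$ on $[0,t_1]$, where $t_1\le1$. Its \emph{cost}, and the \emph{excess} of a trajectory, are respectively
\[
\log\la(0)+\int_0^{t_1}\Big(\la+\frac{|\dot\la|}{\la}\Big)dt
\qquad\text{and}\qquad\int_0^{t_1}(|w_x|-\la^2)_+\,dt .
\]
The cost of a maximum of weights is at most the sum of their costs. We also put
\[
N(T)=\|T\|_{L^\infty}+\|T_x\|_{L^{4/3}}+\|T_z\|_{L^\infty_xL^{4/3}_z}.
\]

\begin{lemma}\label{stab}
Consider a smooth solution on $[0,t_1]$ with $|\bu|+|\nabla u|+N(T)\le20$.
\begin{enumerate}
\item[(a)] Let $(V^*,T^*)$ come from an approximate solution of \eqref{red} obeying the same bound. Then $\|(V-V^*,T-T^*)\|_{L^1}$ is bounded by a constant times the sum of its initial value and the $L^1$ norms of the errors in \eqref{sys}.
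\item[(b)] Let $M\ge2$ and let $\la$ have cost at most $\log M$. Along a trajectory of excess at most $2$, the differential of the flow between any two times is bounded by $M^C$.
\item[(c)] Suppose in addition that $\|(V,T)\|_{C^7}\le M$, that the initial data are bounded by $M$ in $C^{k+8}$, and that $\operatorname{supp}T$ lies in a union $E$ of trajectories of excess at most $2$. Then $\|(V,T)\|_{C^k}\le M^{C_k}$. The same bound holds for solutions of the linearized system, if their data and sources are bounded by $M$ in $C^{k+8}$ and those of the temperature are supported in $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(V',T')$ solve the linearized system. The operator $\nabla e^{t\Delta}$ maps $L^1$ into $L^1_xL^4_z\cap L^4_xL^1_z$ with norm $Ct^{-7/8}$. Moreover $\|u'\|_{L^4}\le C\|\omega'\|_{L^4_xL^1_z}$, and $\G$ maps $L^1$ into $L^1_xL^\infty_z$. Hence, up to the contribution of data and sources, H\"older's inequality gives
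\begin{equation}\label{L1}
\|V'\|_{L^1}+\|\bu'\cdot\nabla T\|_{L^1}\le C\|T'\|_{L^1}+C\int_0^t(t-s)^{-7/8}\|(V',T')\|_{L^1}\,ds .
\end{equation}
The same holds for the difference in (a), with $\nabla T^*$ in place of $\nabla T$. Transport preserves the $L^1$ norm, so (a) follows.

For (b), measure a tangent vector $(X,Z)$ by $\la|X|+|Z|$. Since $\nabla u$ and $w_z$ are bounded, the logarithmic derivative of this length is at most
\begin{equation}\label{rate}
C\big(\la+|\dot\la|/\la+(|w_x|-\la^2)_+\big)
\end{equation}
in absolute value.

For (c), apply the operators $(\la^{-1}\pp_x)^i\pp_z^j$, $i+j=n$, to the linearized system. The commutator terms of order $n$ in the transport equation have coefficients bounded by $n$ times \eqref{rate}. We remove the last term of \eqref{rate} by an integrating factor along trajectories, which is bounded above and below on $E$. The terms with $n$ derivatives on $\bu'$ are estimated by \eqref{L1}. In doing so we compare $\la(s)$ with $\la(t)$, at the price of a factor $\exp(n\int_s^t|\dot\la|/\la)$. All remaining terms are of lower order. Gronwall's inequality and induction on $n$ give a bound $M^{C_n}$ in $W^{n,1}\subset C^{n-2}$.

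The same computation applies to the solution itself. For $n\ge8$, each of its lower order terms is a product of two derivatives of order at most $n-1$, one of which has order at most $n-3$. So the induction closes again.
\end{proof}

We will often use the following consequence of (b) and (c). A trajectory of excess at most $1$ moves by at most $M^C\epsilon$ if the velocity field, or the position at one time, is perturbed by $\epsilon\le M^{-C'}$. In such a neighborhood the flow maps are bounded by $M^{C_k}$ in $C^k$.

\section{Focusing in a model equation}\label{S-3}

Throughout the paper $m=25$ and $k_1=50$, and $\eta,\ep>0$ are sufficiently small absolute constants. Put $S=4/\ep$ and $B=S^m$. Fix a smooth function $v$ with $0\le v'\le1$ such that
\[
v(\xi)=\xi\ \ (|\xi|\le\tfrac12),\qquad v=1\ \ (\xi\ge2),\qquad v=-B\ \ (\xi\le-2B),
\]
and let $W=vv'$. The origin is a saddle point of $\xi''=W(\xi)$, with unstable curve $\xi'=v(\xi)$ and stable curve $\xi'=-v(\xi)$.

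We identify monic polynomials $q$ of degree $m-2$ with points of $\R^{m-2}$. We take $q$ close to
\[
q^0(s)=1+s+\dots+s^{m-2},
\]
and define $p$ by $p''=q$, $p(0)=p'(0)=0$. For large $\La$ we consider
\begin{equation}\label{model}
\frac{dy}{ds}=\nu+f_1,\qquad\frac{d\nu}{ds}=\La W(\xi)+f_2,\qquad \xi=\La(y-p(s)),
\end{equation}
where
\begin{equation}\label{fsmall}
\|f(s,\cdot)\|_{C^{m+5}(|y|,|\nu|\le R_0)}\le\La^{-2K},\qquad -2S\le s\le2 .
\end{equation}
The moving saddle acts like a piston: it emits particles to both sides, and its acceleration makes them focus.

Let $f=0$. In the fast time $\La s$, the variables $(\xi,\nu-p',s)$ solve a smooth system with the small parameter $1/\La$. By Fenichel's theorem \cite{Fen}, the unstable manifold of a compact family of hyperbolic equilibria persists as a locally invariant manifold, of any prescribed finite smoothness jointly in the variables and parameters. We obtain a locally invariant graph
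\[
\nu-p'(s)=v_\La(\xi,s),\qquad -3B\le\xi\le3,\quad -2S\le s\le 2,
\]
with $v_\La=v+O(1/\La)$ in any prescribed $C^k$. For general $f$, let $\mathcal C_s$ be the arc transported by \eqref{model} from
\[
\mathcal C_{-S}=\{|\xi|\le1,\ \nu-p'=v_\La-\La^{-K}\}.
\]
Where this arc is a graph over $y$, we call the $y$-derivative of $dy/ds$ along it the \emph{stretching rate}.

\begin{proposition}\label{piston}
There are constants $R_0,K,C$, a closed ball $\mathcal U$ centered at $q^0$, and a diffeomorphism $\mathcal N$ of $\mathcal U$ onto a neighborhood of $0=\mathcal N(q^0)$, with the following properties for $q\in\mathcal U$ and large $\La$. The arc contains a particle $P'$ near which, at a time $s_c$ close to $1$, it has the form
\[
y-y_{P'}=Y(\nu-\nu_{P'}),\qquad Y'(0)=0 .
\]
Both $P'$ and $s_c$ depend continuously on $q,\La,f$. The Taylor coefficients of $Y$ at $0$ satisfy
\begin{equation}\label{jets}
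(Y_2,\dots,Y_{m-1})=\mathcal N(q)+O(1/\La).
\end{equation}
If moreover $q=q^0+O(1/\La)$, then:
\begin{enumerate}
\item[(a)] $s_c=1+O(1/\La)$, and $P'$ has $\xi=\La/m+O(1)$ at that time.
\item[(b)] On a fixed interval around $0$, $Y$ is bounded in $C^{m+4}$ and $|Y^{(m)}/Y^{(m)}(0)-1|\le1/10$. Also $Y_m=-1/m+o(1)$. The particles in this interval stay in $\xi\ge3$ for $1/2\le s\le1+o(1)$, and the integral of their stretching rate over $[-S,1/2]$ is at least $(S-1)\La$.
\item[(c)] Except for these particles at times $s>1/2$, the arc is a graph over $y$ for $-S\le s\le1+o(1)$, with stretching rate in $[-C,\La+C]$.
\item[(d)] $P'$ has $\xi=o(1)$ at $s=-S$. At an earlier time $s_0=-S-O(\La^{-1}\log\La)$ it has $\xi=3$ and $\nu-p'=-1+o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $f=0$, and consider the arc issued from the part $|\xi|\le3/2$ of the invariant graph. For $-3B\le\xi\le3$ its stretching rate is $\La v'(\xi)+O(1)$. A particle that crosses $\xi=2$ at time $\varsigma$ continues along the ray
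\[
y=p(\varsigma)+(p'(\varsigma)+1)(s-\varsigma),\qquad\nu=p'(\varsigma)+1,
\]
up to $O(1/\La)$ in any fixed $C^k$. On these rays
\[
\pp_\varsigma y=-1+q(\varsigma)(s-\varsigma),\qquad\pp_\varsigma\nu=q(\varsigma).
\]
For $q=q^0$, $\pp_\varsigma y$ is affine in $s$. It equals $-1$ at $s=\varsigma$, and $-\varsigma^{m-1}$ at $s=1$. Since $m-1$ is even, it is negative for $\varsigma\le s\le1$, except at $(\varsigma,s)=(0,1)$. In particular the rays do not return to the support of $W$. At $s=1$, the ray $\varsigma=0$ has $y-p=\int_0^1\varsigma^{m-1}d\varsigma=1/m$, and near it $Y(\bar\nu)=-\bar\nu^m/m+O(\bar\nu^{m+1})$. On the rays that leave to the left, $\pp_\varsigma y=B+q(\varsigma)(s-\varsigma)\ge1$. Every particle passes from $\xi=1/2$ to $\xi=2$ in a time $O(1/\La)$, and has stretching rate $\La+O(1)$ before that. This proves (a)--(c) for the unperturbed arc. We fix $R_0$ so that all this motion takes place in $|y|,|\nu|\le R_0/2$.

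For $q$ near $q^0$, the derivative $\pp_\varsigma y$ vanishes at the time $s_q(\varsigma)=\varsigma+1/q(\varsigma)$, and $dy/d\nu=s-s_q(\varsigma)$. Let $\mathcal N(q)$ consist of the Taylor coefficients of orders $2,\dots,m-1$ of $y$ as a function of $\nu$, at $\varsigma=0$ and $s=s_q(0)$. It is an invertible triangular transform of $(s_q'(0),\dots,s_q^{(m-2)}(0))$, and it vanishes at $q^0$. If $\dot q$ is in the kernel of its differential at $q^0$, then $(1-\varsigma)^2\dot q$ equals a constant $c$ modulo $\varsigma^{m-1}$. Thus
\[
\dot q=c\sum_{j\le m-2}(j+1)\varsigma^j .
\]
Since $\deg\dot q\le m-3$, we get $c=0$. So $\mathcal N$ is a diffeomorphism on a small ball $\mathcal U$.

We now compare $\mathcal C_s$ with the unperturbed arc $\nu=\nu_0(y,s)$. For $s\le1/2$ we have $\pp_y\nu_0\ge-C$ and $\|\nu_0\|_{C^{m+6}}\le\La^C$. The difference $\tilde\nu$ of the two graphs solves
\[
\tilde\nu_s+(\nu_0+\tilde\nu+f_1)\tilde\nu_y+(\pp_y\nu_0)\tilde\nu=f_2-f_1\pp_y\nu_0 .
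\]
In the equation for $\pp_y^j\tilde\nu$, the coefficient of $\pp_y^j\tilde\nu$ is $(j+1)\pp_y\nu_0+o(1)\ge-C$. Induction on $j$ and a continuity argument give $\|\tilde\nu\|_{C^{m+4}}\le\La^{C-K}$, with $C$ independent of $K$. The endpoints of $\mathcal C_s$ leave the support of $W$ in a bounded fast time, so they stay over the longer unperturbed arc. The same argument works slightly beyond $s=1$ to the left of the ray $\varsigma=1/4$. To the right of the ray $\varsigma=1/3$ we have $W=0$ for $s\ge1/2$, and we compare the flow maps directly.

Let $P'$ be the particle which at $s=1/2$ has the same $y$ as the ray $\varsigma=0$. By the lower bound on the stretching rate, particles with the same $y$ at $s=1/2$ are $\La^{C-K}$-close at all earlier times. For large $K$, this proves \eqref{jets}, (a)--(c) and the first claim of (d).

Finally, along $P'$ put $\upsilon=\nu-p'-v_\La$, so that $\upsilon(-S)=-\La^{-K}$. In the backward fast time, and as long as $|\xi|\le1/2$,
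\[
\dot\upsilon=(1+O(1/\La))\upsilon+O(\La^{-2K}),\qquad\dot\xi=-\xi-\upsilon+O(1/\La).
\]
Hence $\xi=-\upsilon/2+o(1)$. After a fast time $O(\log\La)$ the particle is at $\xi=1/4$, within $o(1)$ of the stable curve. It follows this curve to $\xi=3$ in a bounded fast time.
\end{proof}

A parabolic filament with cross-section $\Theta$ will generate the Abel transform of $\Theta$. We need a cross-section that generates $W$ and that has a gap at the focus.

\begin{lemma}\label{abel}
Given $K',R'$, there are smooth functions $\Theta$, depending continuously on large $\La$ and bounded in every $C^k$, with the following properties. They are supported in $|\xi|\le\La^C$, they vanish for $|\xi-\La/m|\le\La^{1/2}$, $\max|\Theta|\ge c>0$, and
\[
\Big|\pp_\xi^j\Big(\int_\R\Theta(\xi-\varrho^2)\,d\varrho-W(\xi)\Big)\Big|\le\La^{-K'}\langle\xi\rangle^{-1/2}
\qquad(\xi\ge-R'\La,\ j\le k_1).
\]
\end{lemma}

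\begin{proof}
The integral equals $\xi_+^{-1/2}*\Theta$. Let $W_\La=W+\La^{-1}W_1(\xi/\La)$, with $W_1$ supported in $(-2R',-R')$. The function $\Theta_0=\pi^{-1}\xi_+^{-1/2}*W_\La'$ satisfies $\xi_+^{-1/2}*\Theta_0=W_\La$. For $\xi>2$,
\[
\Theta_0(\xi)=-\frac1{2\pi}\int(\xi-\xi')^{-3/2}W_\La(\xi')\,d\xi' .
\]
The functions $(1/m-\cdot)^{-3/2-j}$, $j\le n$, are linearly independent on $(-2R',-R')$. So we can choose $W_1$, bounded in a fixed finite-dimensional space, such that $\Theta_0$ vanishes to order $n$ at $\La/m$. Now cut $\Theta_0$ off near $\La/m$ at the scale $\La^{1/2}$, and for $\xi\ge\La^n$ at the scale $\La^n$. Each cut changes the transform and its derivatives by $O(\La^{1-n/2})\langle\xi\rangle^{-1/2}$. It remains to take $n$ large.
\end{proof}

We use this lemma with $K'=2K+k_1$, and with $R'$ so large that $\xi\ge-R'\La$ in the region of \eqref{fsmall}.

\section{Focusing configurations of the reduced system}\label{S-4}

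Our solutions stay close to the exact shear flow
\[
U(z,t)=e^{-t}\cos z+e^{-4t}\cos2z,\qquad w=T=0 .
\]
At $t=0$, $U$ takes the value $-1$ only at $z_1=\pi/2$ and $z_2=2\pi/3$. At these heights $U_z$ equals $-1$ and $\sqrt3/2$, and $U_t$ equals $4$ and $5/2$.

Let $\ell>0$ be small. A \emph{configuration of scale $\ell$} consists of:
\begin{itemize}
\item times $0\le t_b\le t_c-8\ell$ and $t_1=t_c+\ell$;
\item a smooth solution of \eqref{red} on $[0,t_c+8\ell]$;
\item two trajectories $P=(X_P,Z_P)$ and $Q=(X_Q,Z_Q)$;
\item a material arc $\Gamma_t$, $t_b\le t\le t_1$, containing $P$;
\item a weight $\la$ and a number $\la_*\in[1,1/\ell]$.
\end{itemize}
They are subject to the conditions (C1)--(C5) below, which involve two large constants $C_0$ and $k_0$.

\smallskip
\noindent\textbf{(C1)} The following quantities are at most $\eta-\ell$: the time $t_c$; the distance from $(Z_P,Z_Q)(t_c)$ to one of the points $(z_1,z_2)$, $(z_2,z_1)$; and
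\[
\sup\big(|u-U|+|\pp(u-U)|+|w|+N(T)\big).
\]
Moreover $\|(\psi,T)(0)\|_{C^{k_0}}\le\ell^{-2k_0}$, and
\begin{equation}\label{scale}
\ell^j\|\pp^j(\pp u,w,T)\|_{L^\infty}\le\ell^{1/4},\qquad1\le j\le k_1 .
\end{equation}

\noindent\textbf{(C2)} At time $t_c$ we have $X_P=X_Q$ and $\dot X_P=\dot X_Q$, and $T$ vanishes on the box $|x-X_Q|\le10^m\ell^2$, $|z-Z_Q|\le10^m\ell$. The arc $\Gamma_t$ lies within distance $\eta$ of $P(t)$, and at distance at least $\ell^3$ from $\operatorname{supp}T(t)$.

\smallskip
\noindent\textbf{(C3)} The cost of $\la$ is at most $4C_0|\log\ell|$. The excess is at most $1-\ell$ for $Q$, for all trajectories in $\operatorname{supp}T$, and for $P$ on $[0,t_b]$.

\smallskip
To state the next condition, put at time $t_c$
\[
\alpha_P=u_z(P),\qquad\alpha_Q=u_z(Q),\qquad g=\ddot X_Q-\ddot X_P,\qquad e=-\operatorname{sgn}g .
\]
By (C1), $|g|=3/2+O(\eta)$, and $|u_z|\ge1/2$ within distance $1/20$ of the heights $z_1,z_2$. Introduce
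\[
\hat t=(t-t_c)/\ell,\qquad\hat x=(x-X_P(t))/\ell^2,\qquad\hat z=(z-Z_P(t))/\ell .
\]
By \eqref{scale}, on bounded sets of these variables the velocity field is $(\alpha_P\hat z,0)$ and the abscissa of $Q$ is $g\hat t^2/2$, up to $O(\ell^{1/4})$ in $C^{k_1-1}$. Hence for each time with $|\hat t|\le8$, exactly one particle near $P$ has the same abscissa and horizontal velocity as $Q$ at that time. At time $t_c$ these particles form a curve $x=\phi_Q(z)$. The fold of this material curve follows $Q$ exactly. We label heights at time $t_c$ by
\[
z=Z_P(t_c)+g\ell\ga/\alpha_P .
\]
The particle of this curve with label $\ga$ is tangent to $Q$, in the above sense, at a time $t(\ga)=t_c+\ell\ga+O(\ell^{5/4}\ga^2)$.

\smallskip
\noindent\textbf{(C4)} The arc $\Gamma_{t_c}$ contains the \emph{core} $x=\phi_Q(z)+D(\ga)$, $|\ga|\le7$, where
\[
eD(\ga)=\ell^2\Big(\sum_{j=2}^{m-1}\beta_j\ga^j+\varkappa(\ga)\ga^m\Big),\qquad|\beta|\le\eta,\quad\|\varkappa-1\|_{C^3}\le\eta .
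\]

We call $\beta\in\R^{m-2}$ the \emph{defect}. By Taylor's formula, the abscissa $X(t,\ga)$ of a core particle satisfies
\begin{equation}\label{core}
X(t,\ga)-X_Q(t)=-\tfrac g2(t-t(\ga))^2A_1+D(\ga)A_2,
\end{equation}
where $A_i=1+o(1)$ in $C^3$ as functions of $(\hat t,\ga)$, and $A_i(0,0)=1$. Here and below $o(1)$ refers to $\ell\to0$. Thus, up to a small error in $C^3$,
\begin{equation}\label{core2}
e\hat x=\tfrac{|g|}2(\ga^2-2\hat t\ga)+\ga^m .
\end{equation}

\noindent\textbf{(C5)} Remove from $\Gamma_t$ the particles with $|\ga|<2$ when $\hat t>-2$. What remains is a graph $z=h(x,t)$. At time $t_b$ we have $\|h\|_{C^{k_0}}\le\ell^{-2k_0}$, and the endpoints are at horizontal distance at least $\ell^3$ from $P$. We have $|w_x|\le C_0^2\la_*^2$ on all of $\Gamma_t$, and the velocity $b(x,t)=u(x,h,t)$ satisfies
\begin{equation}\label{ole}
-\frac{C_0}{|t-t_c|+\ell}\le b_x\le\la_* .
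\end{equation}
With $\sigma=\la_*(t_1-t_b)$, every core particle satisfies
\begin{equation}\label{stretch}
\int_{t_b}^{t_c-4\ell}b_x\,dt\ge(1-\ep)\sigma-|\log\ell| .
\end{equation}
Finally $|\log\ell|^{9/8}\le\sigma\le|\log\ell|^{3/2}$, unless the configuration is one of the following initial ones.

\smallskip
The \emph{initial configurations} consist of the shear flow, with $t_b=0$, $t_c=8\ell$, $Z_P=z_1$ and $\la=\la_*=1$. The particle $Q$ is determined by (C2). The arc is just the core, with $\varkappa=1$ and any $|\beta|\le\eta$. Condition (C5) follows from \eqref{core2}, and the other conditions are immediate.

The constants are chosen in the following order: those of section \ref{S-3}; $C_0$; the number $J$ of Lemma \ref{ref}; $k_0$; the exponents $C_1,C_2$ below; and last an upper bound for $\ell$.

We call a quantity \emph{moderate} if it is bounded by a fixed power of $1/\ell$. For a function this is meant to include all the derivatives that are used. The construction consists of finitely many operations, each of which loses finitely many derivatives, and $k_0$ is taken larger than the total. By Lemma \ref{stab}, the solution of a configuration is moderate on $[0,t_1]$.

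\section{Addition of a thin layer}\label{S-5}

Fix a configuration, and denote its solution by $\psi^0,\bu^0,T^0$. Put $t_a=t_c-4\ell$ and $t_d=t_c-3\ell$. Let $r=\ell^{C_1}$ with $C_1$ large. Let $r'=r$, except that $r'=\exp(-|\log\ell|^{9/8})$ for an initial configuration. Define
\[
\rho(t)=r'\exp(-\la_*(t-t_b)),\qquad\de=\rho(t_1),\qquad\La=|\log\de|^{9/8}.
\]
Then
\begin{equation}\label{delta}
|\log\ell|^{9/8}\le|\log\de|\le|\log\ell|^2 .
\end{equation}
We write $A\preceq A'$ if $|A|\le\de^{-C\ep}|A'|$ with an absolute constant $C$, and $A\asymp A'$ if $A\preceq A'\preceq A$. By \eqref{delta}, moderate quantities are $\preceq1$. In $\de^c$, the letter $c$ stands for a positive absolute constant.

Let $\mathcal D$ be the set of points $(x,t)$ lying under the arc, minus $\{\hat t\ge-2,\ |\hat x|\le3^m\}$. By \eqref{core2}, particles near the arc cross $|\hat x|=3^m$ only inwards. So $\mathcal D$ is invariant under their backward flow. Over $\mathcal D$ we use the coordinate $\zeta=z-h(x,t)$, in which the material derivative is
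\[
\mathcal L=\pp_t+(b+\zeta b_1)\pp_x+(-b_x\zeta+\zeta^2b_2)\pp_\zeta .
\]
We write $f\in\Sy^n$ if $(|\zeta|+\rho)^{j-n}\pp_\zeta^j\pp_{x,t}^if$ is bounded by a power of $1/\ell$ for all the $i,j$ that are used. The \emph{tube} is the set of trajectories which at time $t_b$ lie in $|x-X_P|\le3\sqrt r$, $|\zeta|\le r'/\ell$.

Let $\mathcal Y$ be the function transported by $\bu^0$ that equals $z-h$ at time $t_d$. The vertical and horizontal thicknesses of the new layer will be
\[
d_0=r'\exp\Big(-\int_{t_b}^{t_d}b_x(X_P,t)\,dt\Big),\qquad d=\frac{d_0}{|\mathcal Y_x(P(t_c),t_c)|}.
\]
The denominator is comparable to $1/\ell$, by \eqref{core2}. We define a time scale $\tau$ and an amplitude $a$ by
\begin{equation}\label{amp}
\varkappa(0)\ell^{2-m}\tau^m=\frac{\La d}{m(m-1)},\qquad
-a\,\alpha_QG(Z_Q,Z_P)\frac{\sqrt{2|g|d}}{|\alpha_P|}=\frac{e\La^2d}{\tau^2},
\end{equation}
with the heights taken at $t_c$. By \eqref{ole} and \eqref{stretch},
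\[
d\asymp d_0\asymp\de,\qquad\tau\asymp\de^{0.04},\qquad a\asymp\de^{0.42}.
\]

Let $\chi_0$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\pm$ be the sign of $e\mathcal Y_x$ at $P(t_c)$, and put
\[
\vartheta_b=\chi_0\big((x-X_P(t_b))/\sqrt r\big)\,\Theta(\pm\zeta/r').
\]
We define a scalar $\vartheta$ transported by $\bu^0$. For an initial configuration, $\vartheta(0)=\vartheta_b$. Otherwise we transport $\vartheta_b$ from $t_b$ back to time $0$ and mollify it at the scale $\ell^{C_2}$ to obtain $\vartheta(0)$. Then
\begin{equation}\label{seed}
\|\vartheta(0)\|_{C^k}\le C_k\ell^{-C_2k}\qquad\text{for every }k .
\end{equation}
By (C3) and Lemma \ref{stab}, the flow maps involved are moderate. So for large $C_2$ we have $\vartheta(t_b)=\vartheta_b+O(\ell)$ in $C^{k_1}$, with support within $r^2$ of that of $\vartheta_b$.

\begin{lemma}\label{trans}
\begin{enumerate}
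\item[(a)] The function $h$ is moderate on $\mathcal D$. The tube stays within $\ell^{-C}r'$ of $\Gamma_t$, with $C$ independent of $C_1$, and away from its endpoints. For $t\ge t_a$, its part with $|\hat x|\le6^m$ is at distance $\preceq\de$ from the core.
\item[(b)] If $f$ is supported in the tube, $f(t_b)$ obeys the bounds of $\Sy^0$ and $\mathcal Lf\in\Sy^0$, then $f\in\Sy^0$. In particular $\vartheta\in\Sy^0$.
\item[(c)] At time $t_d$ and for $|x-X_P|\le r$, we have $\vartheta=\Theta(\pm\zeta/d_0)+O(\ell)$, with $k_1$ derivatives in $(x/r,\zeta/d_0)$. There $\vartheta=0$ if $\pm\zeta/d_0$ is at distance at least $1$ from $\operatorname{supp}\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $b_x=u_x+u_zh_x$, the slope $h_x$ is moderate. For $k\ge2$, the equation $h_t+\pp_x[\psi^0(x,h,t)]=0$ expresses $(\pp_t+b\pp_x+(k+1)b_x)\pp_x^kh$ through lower derivatives of $h$. The time integral of the lower bound in \eqref{ole} is $O(|\log\ell|)$. So $h$ is moderate, by induction on $k$, and so are $b_1,b_2$.

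The same lower bound shows that $|\zeta|$ grows at most by a moderate factor in the tube. It also shows that horizontal distances shrink at most by a moderate factor, up to an error $\ell^{-C}r'$. Thus the tube avoids the endpoints. Furthermore, a trajectory that is over the core at time $t_a$ has been $\ell^{-C}r'$-close to a core particle since $t_b$. By \eqref{stretch} it has $\zeta(t_a)\preceq\de$. On $[t_a,t_1]$ the flow is uniformly bi-Lipschitz by \eqref{scale}, and by (C5) the rest of the arc does not reach $|\hat x|\le6^m$.

(b) Let $Z_1=\sqrt r\,\pp_x$, $Z_2=\zeta\pp_\zeta$ and $Z_3=\rho\pp_\zeta$. In the tube,
\[
[Z_1,\mathcal L]=b_xZ_1,\qquad[Z_2,\mathcal L]=0,\qquad[Z_3,\mathcal L]=(\la_*-b_x)Z_3,
\]
up to combinations of the $Z_i$ with coefficients $O(\ell^{-C}\sqrt r)=O(1)$. By \eqref{ole}, the three displayed coefficients are bounded below by $-C_0/(|t-t_c|+\ell)$. Apply a product of $k$ of these fields to $f$. The terms of order $k$ cause only moderate growth, and the others are moderate by induction. Time derivatives are then read off from the equation.

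(c) Put $\tilde\zeta=\zeta\exp\int_{t_b}^tb_x(X_P,t')\,dt'$. In the variables $(x-X_P,\tilde\zeta)$ the vector field is moderate and tangent to $\tilde\zeta=0$. Its linearization at the origin keeps $\tilde\zeta$ constant, and has moderate growth backward in time. So the map from time $t_d$ to time $t_b$ is moderate on a ball of radius $\ell^C$, with exponents independent of $C_1$. On the relevant set it multiplies $\tilde\zeta$ by $1+O(\ell^{-C}r)$, and takes values where $\chi_0=1$. Since $\tilde\zeta/r'=\zeta/d_0$ at time $t_d$, the claim follows for large $C_1$.
\end{proof}

The layer displaces itself by much more than its thickness, so it cannot be treated as a passive scalar. We first construct a reference solution which contains all of its influence except that of the folding part. Let $\chi$ be a fixed smooth function of $(\hat x,\hat t)$ such that
\[
\chi=1\ \text{ if }\hat t\le-\tfrac72\text{ or }|\hat x|\ge5^m,\qquad
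\chi=0\ \text{ if }\hat t\ge-3\text{ and }|\hat x|\le4^m .
\]

\begin{lemma}\label{ref}
For any $J$ there are $\psi^r,T^r,h^*$, differing from $\psi^0,T^0,h$ by $a$ times moderate functions, and $\theta\in a\Sy^0$, $\Psi\in a\Sy^3$, with the following properties. The functions $T^r$ and $\theta$ are supported in the supports of $T^0$ and $\vartheta$, and $\Psi$ is supported in $|\zeta|\le\ell^4$ over $\operatorname{supp}\chi$, with $\Psi=\Psi_\zeta=0$ at $\zeta=0$. Evaluate $\theta$ and $\Psi$ at $\zeta=z-h^*$, and put
\[
\psi^*=\psi^r+\Psi,\qquad T^*=T^r+\chi\theta .
\]
Then, up to errors $O(\de^J)$ in $C^{10k_1}$, we have $\mathcal V(\psi^*)=T^*_x$, the functions $T^r$ and $\theta$ (over $\mathcal D$) are transported by $\bu^*$, and the graph of $h^*$ is transported by $\bu^r$. For $t<t_b$ it is understood that $\Psi=0$ and that $\theta/a$ is moderate. The pair $(\psi^*,T^*)$ is continuous at $t_b$, and $T^*(0)=T^0(0)+a\vartheta(0)$. If the configuration is not initial, then $\psi^*(0)=\psi^0(0)$.
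\end{lemma}

\begin{proof}
We regard $a$ as a formal parameter and determine the coefficients $\psi_j,T_j,h_j,\theta_j,\Psi_j$ of $a^j$. If $t_b>0$, we expand \eqref{red} directly on $[0,t_b]$. The coefficients are moderate by (C3) and Lemma \ref{stab}(c). Those of the temperature split into parts supported in $\operatorname{supp}T^0$ and in $\operatorname{supp}\vartheta$.

For $t\ge t_b$, the stream function in the coordinates $(x,\zeta)=(x,z-h^*)$ is
\[
\mathcal H=\psi^r(x,h^*+\zeta,t)-\psi^r(x,h^*,t)+\Psi .
\]
With an auxiliary unknown $\mathcal R(x,\zeta,t)$, we solve
\begin{align}
&\theta_t+\mathcal H_\zeta\theta_x-\mathcal H_x\theta_\zeta=0,\label{E1}\\
&\mathcal V(\psi^r+\Psi)-\mathcal V(\psi^r)-\pp_x(\chi\theta)=\mathcal R,\label{E2}\\
&\mathcal V(\psi^r)-T^r_x=-\mathcal R(x,z-h^*,t),\qquad T^r_t+\bu^r\cdot\nabla T^r=0,\label{E3}\\
&h^*_t+\pp_x[\psi^r(x,h^*,t)]=0 .\label{E4}
\end{align}
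Equation \eqref{E2} is rewritten in the variables $(x,\zeta,t)$ before it is expanded. Suppose that the coefficients of order less than $j$ are known. We treat the four equations in turn.

The known coefficients of $\mathcal H$ lie in $\Sy^1$. So \eqref{E1} says that $\mathcal L\theta_j$ is a known element of $\Sy^0$, supported in $\operatorname{supp}\vartheta$. Lemma \ref{trans}(b) gives $\theta_j\in\Sy^0$, and $\theta_1=\vartheta$.

Equation \eqref{E2} takes the form
\[
-(1+h_x^2)\pp_\zeta^4\Psi_j+\mathcal P\Psi_j=f_j+\mathcal R_j .
\]
Here $f_j\in\pp_\zeta\Sy^0+\Sy^0$ is known, and $\mathcal P$ is a differential operator with moderate coefficients, of order at most three in $\zeta$. Integration from $\zeta=0$ maps $\pp_\zeta\Sy^0$ into $\Sy^0$, and $\Sy^n$ into $\Sy^{n+1}$ for $n\ge0$. Integrating four times, we obtain an approximate solution in $\Sy^3$ with a remainder in $\Sy^0$. Each repetition improves the remainder from $\Sy^n$ to $\Sy^{n+1}$. Elements of $\Sy^n$ have $n$ moderate derivatives. After finitely many repetitions and a cutoff to $|\zeta|\le\ell^4$, we obtain $\Psi_j\in\Sy^3$ with $\mathcal R_j$ moderate. Both are supported over the projection of $\operatorname{supp}(\chi\vartheta)$, and we extend them by zero.

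Next, \eqref{E3} is the linearized system for $(\psi_j,T_j)$ with moderate sources, and Lemma \ref{stab}(c) applies. Finally, \eqref{E4} says that $\pp_th_j+\pp_x(bh_j)$ is moderate, so $h_j$ is moderate by \eqref{ole}.

At time $t_b$ we take $h_j=0$. If $t_b>0$ we match the expansion on $[0,t_b]$, subtracting $\Psi_j(t_b)$ from the coefficient of the stream function. This is allowed, since $\rho(t_b)=r$ makes $\Psi_j(t_b)$ moderate. For an initial configuration all coefficients $\psi_j,T_j,\theta_j$ start from zero, except $\theta_1$.

Truncate the series at a high order. Taylor's formula in $a\preceq\de^{0.42}$ bounds the errors, because each derivative costs at most $1/\de$ times a moderate factor. Lastly, $\Psi$ vanishes near $\operatorname{supp}T^r$ by (C2), so $T^r$ is also transported by $\bu^*$.
\end{proof}

From now on $(\psi,T)$ denotes the \emph{exact} solution of \eqref{red} with the initial data $(\psi^*,T^*)(0)$. Let $\la_1$ be the weight that equals $2C_0\la_*$ for $t\ge t_b$, equals $1$ for $t\le t_b-1/\la_*$, and is affine in between. The cost of $\max(\la,\la_1)$ is at most $(2C_0+o(1))|\log\de|$.

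\begin{lemma}\label{early}
If $J$ is large, $(\psi,T)$ exists for $t\le t_a+\ell/2$, and there it differs from $(\psi^*,T^*)$ by $O(\de^{100})$, with $k_1+5$ derivatives in space and time. With respect to $\max(\la,\la_1)$, its trajectories issued from $\operatorname{supp}T^0(0)$, and those which are in the tube at time $t_b$, have excess at most $1-3\ell/4$ on this interval.
\end{lemma}

\begin{proof}
Assume that $(V-V^*,T-T^*)$ is at most $\de^{50}$ in $C^7$ up to some time. Then $\bu-\bu^0\preceq a$ in $C^1$. By Lemma \ref{stab}(b), the trajectories listed in (C3) move by at most $\de^c$, and their excess changes by at most $\de^c$. Before $t_b$, the tube trajectories are $\ell^{-C}\sqrt r$-close to $P$, so their excess is at most $1-\ell+\ell^2$.

After $t_b$ we use the coordinates $(x,z-h^*)$. In them the vector field differs from that of $\mathcal L$ by
\begin{equation}\label{pert}
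\big(O(\ell^{-C}a),\ O(\ell^{-C}a)\,\zeta\big)+O(\de^{49}).
\end{equation}
Thus, as in Lemma \ref{trans}(a), these trajectories stay so close to $\Gamma_t$ that $|w_x|\le\la_1^2$ on them.

The two families of trajectories cover $\operatorname{supp}T$. Lemma \ref{stab}(c) therefore bounds $(V,T)$ in $C^{10k_1}$ by $\de^{-C}$, where $C$ depends on $C_0$ but not on $J$. Such a bound also holds for $(V^*,T^*)$. Moreover $N(T^*-T^0)\preceq a\de^{-1/4}$, so Lemma \ref{stab}(a) bounds the difference in $L^1$ by $C\de^J$. For large $J$, interpolation bounds it by $\de^{1000}$ in $C^{5k_1}$. This closes the continuity argument, and the time derivatives follow from the equations.
\end{proof}

We turn to the interval $[t_a,t_1]$, in which the core folds. Put
\[
|f|_*=\sum_{j\le k_1+1}\de^j|\pp^jf|,
\]
and let $\|f\|_*$ be the supremum of $|f|_*$ over space and this time interval. Errors $O(\de^{10})$ in this norm will be omitted. Since $\ell\|\pp\bu^*\|_*\le C\ell^{1/4}$, transport by $\bu^*$ preserves such norms up to a constant.

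Let $\bar T$ and $\bar\theta$ be transported by $\bu^*$ from $T(t_a)$ and $\theta(t_a)$. Then $\bar\theta=\theta$ over $\mathcal D$, and
\[
\bar T=T^*+\theta^c,\qquad\theta^c=(1-\chi)\bar\theta,\qquad\|\theta^c\|_*\preceq a .
\]
Let $\mathcal Y^*$ be transported by $\bu^r$ from the value $z-h^*$ at time $t_d$, and let $\Gamma^*_t$ be its zero set. By Lemma \ref{trans}(a), $\theta^c$ is supported in a neighborhood $\mathcal O_t$, of width $\preceq\de$, of the core of $\Gamma_t^*$. Let $\mu(x,t)$ be the length of the vertical section of $\mathcal O_t$ at $x$. In \eqref{core2}, the second and third derivatives in $\ga$ do not vanish together. Hence the core has a bounded number of folds, and
\begin{equation}\label{mu}
\mu\preceq\de^{1/3}.
\end{equation}
Call a trajectory \emph{resonant} if at time $t_a$ it satisfies $|\hat x|\le9^m$ and $|z-Z_Q|\le100\ell$.

\begin{proposition}\label{late}
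The exact solution exists up to time $t_1$, and
\begin{equation}\label{lateest}
\|u-u^*\|_*\preceq a\de,\qquad\|w-w^*+\G\theta^c\|_*\preceq a^2\de^{1/3}.
\end{equation}
Along every nonresonant trajectory, $\int_{t_a}^{t_1}|\bu-\bu^*|_*\,dt\preceq a\de$. On all of $[0,t_1]$,
\begin{equation}\label{incr}
\big|\big(u-u^0,\ \pp(u-u^0),\ w-w^0,\ T-T^0\big)\big|\preceq a,\qquad N(T-T^0)\le\de^c,
\end{equation}
and each of the first $k_1$ derivatives in the first estimate costs a factor $1/\de$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We claim that
\begin{equation}\label{cross}
\int_{t_a}^{t_1}\mu(X(t),t)\,dt\preceq\de
\end{equation}
whenever $X$ stays within $\de$ of the abscissa of a nonresonant trajectory of $\bu^*$. The core is a graph over $z$ with bounded slope. So by Fubini's theorem it suffices to bound, for each core particle, the time during which its horizontal distance from the trajectory is $\preceq\de$.

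Suppose first that the trajectory is not within $1/25$ of the height of $P$. While $|\hat x|\le8^m$, its horizontal velocity relative to any core particle then has a fixed sign and is at least $\ell$. This follows from nonresonance near the height of $Q$, and from (C1) elsewhere. So the time is $\preceq\de$.

Otherwise let $(X',Z')$ be the difference of the two positions. It solves a linear system whose matrix is an average of $\nabla\bu^*$, where $|u^*_z|\ge1/2$ and $\ell|\nabla\bu^*|=o(1)$. If $|X'|\le c|Z'|$ at one time, with $c$ small, then $Z'$ is nearly constant and $\dot X'$ has a fixed sign, with $|\dot X'|\ge|Z'|/4$, on the whole interval. So the time is $\preceq\de/(|Z'(t_a)|+\de)$. Integration over the core costs only a logarithm, and \eqref{cross} follows.

\emph{Step 2.} Define $\Xi$ by
\begin{equation}\label{Xi}
(\pp_t+\bu\cdot\nabla)\Xi=\bu-\bu^*\circ(\mathrm{id}-\Xi),\qquad\Xi(t_a)=0,
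\end{equation}
so that $T=\bar T\circ(\mathrm{id}-\Xi)$. Let $\mathcal X$ be the supremum of $|\Xi|_*$ over the nonresonant trajectories. We assume $\mathcal X+\|V-V^*\|_*\le\de$ and $|\bu-\bu^*|\le\de^{1/3}$, and improve these bounds. By Lemma \ref{early}, all initial values at $t_a$, including time derivatives, may be omitted.

On resonant trajectories $T=\bar T=0$, by (C2). Hence, after enlarging $\mathcal O_t$ by $\de$, the chain rule gives everywhere
\begin{equation}\label{B}
|T-\bar T|_*\le\mathcal X\mathcal B,\qquad
\mathcal B=C\ell^{-3/4}+\de^{-C\ep}|a|\Big(\frac{1_{\mathcal D}}{|z-h^*|+\de}+\frac{1_{\mathcal O_t}}{\de}\Big).
\end{equation}
Let $[f]$ be the supremum of $\varrho^{-1}\int_{\Omega}|f|$ over all times and all discs $\Omega$, where $\varrho$ is the radius of $\Omega$. Convolutions in $z$ with bounded kernels are bounded in this norm. Also $\|\nabla e^{t\Delta}f\|_{L^\infty}\le Ct^{-1}[f]$. Splitting Duhamel's integral at $t-s=\de^4$, we obtain
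\[
\Big\|\int_{t_a}^t\nabla e^{(t-s)\Delta}f\,ds\Big\|_{L^\infty}\le C|\log\de|\,[f]+C\de^2\|f\|_{L^\infty},
\]
and the same without the gradient.

We apply this to the difference of the first equations of \eqref{sys} for $V$ and $V^*$, and to its derivatives. We have $T-T^*=(T-\bar T)+\theta^c$, with $[\,|\theta^c|_*]\preceq a\de$ and $[\mathcal B]\le C\ell^{-3/4}$. The equation for $F^*$ has the additional source $\G(\theta(\pp_t+\bu^*\cdot\nabla)\chi)$, which is estimated like $\theta^c$. The terms containing $V-V^*$ are absorbed, because the interval is short. Therefore
\begin{equation}\label{Vest}
\|V-V^*\|_*\le\de^{1-C\ep}|a|+C\ell^{-3/4}|\log\de|\,\mathcal X .
\end{equation}
Next,
\[
w-w^*+\G\theta^c=F-F^*-\G(T-\bar T),
\]
where $|\G\theta^c|_*\preceq a\mu$ and
\begin{equation}\label{Gest}
|\G(T-\bar T)|_*\le\big(C\ell^{-3/4}+\de^{-1-C\ep}|a|\mu\big)\mathcal X .
\end{equation}
By \eqref{cross} and \eqref{delta}, it follows that along nonresonant trajectories
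\[
\int_{t_a}^{t_1}|\bu-\bu^*|_*\,dt\le\de^{1-C\ep}|a|+o(1)\,\mathcal X .
\]
Differentiating \eqref{Xi}, we find along the same trajectories
\[
\frac d{dt}|\Xi|_*\le|\bu-\bu^*|_*+C\big(\ell^{-3/4}+\de^{-1}|\bu-\bu^*|_*\big)|\Xi|_* .
\]
The coefficient of $|\Xi|_*$ has integral $o(1)$. Hence $\mathcal X\preceq a\de$. With \eqref{mu}, \eqref{Vest} and \eqref{Gest}, this closes the continuity argument and gives \eqref{lateest}. Existence follows from Lemma \ref{local}.

\emph{Step 3.} The first part of \eqref{incr} follows from these estimates and Lemmas \ref{ref} and \ref{early}. For the second part, \eqref{B} gives $\nabla(T-\bar T)\preceq a\mathcal B$. By \eqref{mu}, its norm in $L^\infty_xL^{4/3}_z$ is $\preceq a^2\de^{-3/4}\preceq\de^{0.09}$. The norm of $\nabla\bar\theta$ in $L^{4/3}$ is $\preceq a\de^{-1/4}$, and so is its norm in $L^\infty_xL^{4/3}_z$ over $\mathcal D$.

Off $\mathcal D$, the function $\bar\theta$ has been transported by $\bu^r$ since time $t_d$. So $\bar\theta_z\preceq a(1+|\mathcal Y^*_z|/\de)$ there. Writing the core as $x=\phi(z)$, we have $\mathcal Y^*_z\preceq|\phi'|+\de$ on $\mathcal O_t$. Since $\phi$ has a bounded number of intervals of monotonicity, $\int|\bar\theta_z|\,dz\preceq a$. Interpolation with $\bar\theta_z\preceq a/\de$ completes the proof.
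\end{proof}

\section{Derivation of the next configuration}\label{S-6}

The field $\bu^r$ and the curve $\Gamma^*$ are $\de^c$-close to $\bu^0$ and $\Gamma$, with all the derivatives that we use. Let $P^*$ be the trajectory of $\bu^r$ near $P$ at which $\Gamma^*_{t_c}$ has a vertical tangent. Let $Q^*$ be the trajectory of $\bu^r$ near $Q$ which has the same abscissa and horizontal velocity as $P^*$ at time $t_c$. As in section \ref{S-4}, they define a function $D^*$, for which \eqref{core} holds, and a defect $\beta^*=\beta+O(\de^c)$. Put
\[
p(s)=\frac{\ell^2}{\La d}\sum_{j=2}^{m-1}\beta_j^*\Big(\frac{\tau s}\ell\Big)^j+\frac{s^m}{m(m-1)},\qquad q=p'' .
\]
By \eqref{amp},
\begin{equation}\label{A}
\beta=\mathcal Aq+O(\de^c),\qquad\mathcal A\text{ diagonal and invertible},\quad|\mathcal A|\le\de^c .
\end{equation}
\emph{In this section we assume that $q\in\mathcal U$.} We use the variables
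\begin{equation}\label{var}
s=\frac{t-t_c}\tau,\qquad y=\frac{e(x-X_{Q^*}(t))}{\La d},\qquad\nu=\frac{e\alpha_Q\tau(z-Z_{Q^*}(t))}{\La d}.
\end{equation}

For $|s|\le\tau^{-1/2}$, let $(x_f(t),z_f(t))$ be the fold of $\Gamma^*_t$ near $P^*$. It is the critical point in $\ga$ of \eqref{core}, and there $t(\ga)-t\preceq\de\langle s\rangle^{m-1}/\tau$. Substituting this into \eqref{core}, we obtain
\begin{equation}\label{caustic}
\tilde\xi:=\frac{e(x-x_f(t))}d=\La(y-p(s))+O(\de^c\langle s\rangle^m).
\end{equation}

\begin{lemma}\label{field}
In the variables \eqref{var}, the trajectories of the exact solution obey \eqref{model}, with $f$ satisfying \eqref{fsmall}. Moreover, within distance $\de^{1/2}$ of $Q^*$, and for $|s|\le\tau^{-1/2}$ and $\tilde\xi\ge2$,
\begin{equation}\label{tail}
|w-w^r|+d\,|w_x-w^r_x|\le d\tau^{-2}\big(\La^{-2K}\tilde\xi^{-1/2}+\de^{1/5}\big).
\end{equation}
\end{lemma}

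\begin{proof}
By \eqref{core2}, the vertical lines in question meet $\mathcal O_t$ near the fold, and near one more point, where the crossing is transversal. The latter contributes $\preceq a\de$ to $|\G\theta^c|_*$.

Near the fold, $\Gamma_t^*$ has the equation $\tilde\xi=\varrho^2$, for a vertical coordinate $\varrho$ with
\[
dz=(1+O(\de^c))\frac{\sqrt{2|g|d}}{|\alpha_P|}\,d\varrho .
\]
By the definition of $d$, we have $\pm\mathcal Y^*/d_0=(1+O(\de^c))(\tilde\xi-\varrho^2)$. The particles here were $\de^c$-close to $P$ at time $t_d$, and have moved with $\bu^r$ since then. So Lemma \ref{trans}(c) gives
\[
\theta^c=a\big(\Theta(\tilde\xi-\varrho^2)+O(\ell)\big),
\]
with support in $|\tilde\xi-\varrho^2|\le\La^C$. By \eqref{amp}, the contribution of the fold to $-\alpha_Q\G\theta^c$ is therefore
\[
\frac{e\La^2d}{\tau^2}\Big(\int\Theta(\tilde\xi-\varrho^2)\,d\varrho+O\big(\ell^{1/2}\langle\tilde\xi\rangle^{-1/2}\big)\Big).
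\]
This holds with derivatives in $\tilde\xi$. By \eqref{delta}, $\ell$ is smaller than any power of $1/\La$.

Near $Q^*$ we have $\bu^*=\bu^r$. The other terms of $w-w^r$ are $\preceq\de^{1.17}$ by \eqref{lateest}, whereas $d\tau^{-2}\asymp\de^{0.92}$. Lemma \ref{abel} now gives \eqref{tail}. By \eqref{caustic}, it also gives the force $\La W(\xi)$ in \eqref{model}, with an admissible error. The moderate field $\bu^r$ contributes $(\nu,0)+O(\de^c)$. The remainders in \eqref{lateest} contribute $\preceq a\tau$ to $f_1$ and $\preceq\de^{1/4}$ to $f_2$. In these terms a derivative in $y$ costs $\preceq1$, and one in $\nu$ costs $\preceq1/\tau$. This proves \eqref{fsmall} for the derivatives of order at most one in $\nu$.

For the others we use that $T=0$ in the cylinder of radius $\ell^2$ about $Q(t_c)$, for $|t-t_c|\le\ell^4$. There $\omega_t+\bu\cdot\nabla\omega=\Delta\omega$, and $\pp_x^i(u,w,\omega,w_z)\preceq\de^{-i}$ by \eqref{incr}. Apply $\pp_x^i\pp_z^j$ to the equation, and use $u_z=\omega$ and $w_{zz}=-\omega_x$. The interior gradient estimate for the heat equation with bounded drift gives, by induction on $j$ and then on $i$,
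\[
\nabla\pp_x^i\pp_z^j\omega\preceq\de^{-i}
\]
on a smaller cylinder. So $\pp_x^i\pp_z^j\bu\preceq\de^{-i}$ for $j\ge2$, and thus $\pp_y^i\pp_\nu^jf\preceq(\de/\tau)^{j-1}$.
\end{proof}

Proposition \ref{piston} now provides a material arc $\Gamma'$, a particle $P'$ on it, and the times
\[
t_b'=t_c-S\tau,\qquad t_c'=t_c+\tau s_c .
\]
Let $Q'$ be the trajectory near the height of $P$ which at time $t_c'$ has the same abscissa and horizontal velocity as $P'$. Primes denote the quantities of section \ref{S-4} attached to these objects. We define the new scale by
\[
(\ell')^{m-2}=m(\La d)^{m-1}(|g'|\tau)^{-m},
\]
so that $\ell'\asymp\de$. By \eqref{incr}, condition (C1) holds at the scale $\ell'$. For the bound on the initial data we use \eqref{seed}. In the case of an initial configuration we use instead Lemma \ref{ref}, which then holds with any number of derivatives.

On $\Gamma'_{t_c'}$ the new label is given by $\nu-\nu_{P'}=\iota\ga$, where
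\[
\iota=(1+o(1))\frac{eg'\tau\ell'}{\La d}\asymp\tau,\qquad
-ee'\,\frac{\La d\,\iota^m}m=(1+o(1))(\ell')^2 .
\]
We have $x-X_{P'}=e\La d\,Y(\iota\ga)$ on this arc, while $\phi_{Q'}-X_{P'}=-(\ell')^2(g'\ga^2/2+o(1))$ in $C^{m+4}$. So the new defect $\beta'$ is well defined, and \eqref{jets} becomes
\begin{equation}\label{Ap}
\mathcal N(q)=\mathcal A'\beta'+O(1/\La),\qquad\mathcal A'\text{ diagonal and invertible},\quad|\mathcal A'|\le\de^c .
\end{equation}

\begin{proposition}\label{step}
If $q\in\mathcal U$ and $|\beta'|\le\eta$, then these objects, with a suitable weight and with $\la_*'=(\La+C)/\tau$, form a configuration of scale $\ell'$.
\end{proposition}

\begin{proof}
We have checked (C1). By \eqref{Ap}, $q=q^0+O(1/\La)$, so all of Proposition \ref{piston} applies. Part (b) gives $\varkappa'=1+o(1)$ in $C^3$, which proves (C4).

\emph{Condition (C5).} By part (c), the graph property and \eqref{ole} need only be checked for the particles of part (b), at times $s\ge1/2$. They move almost freely. With $\bar\nu=\iota\ga$ we thus have
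\[
\pp_{\bar\nu}y=(1+o(1))Y'(\bar\nu)+(1+o(1))(s-s_c),\qquad\pp_{\bar\nu}\frac{dy}{ds}=1+o(1).
\]
Expand $Y'$ by Taylor's formula and pass to the new variables $\hat x,\hat t$. Up to factors $1+o(1)$,
\[
e'\pp_\ga\hat x=|g'|(\ga-\hat t)+\sum_{j=2}^{m-1}j(\beta_j'+o(1))\ga^{j-1}+c_\ga m\ga^{m-1},\qquad e'\pp_\ga\pp_{\hat t}\hat x=-|g'|,
\]
where $|c_\ga-1|\le1/10$. If $\hat t\le-2$, or if $|\ga|\ge2$ and $\hat t\le1$, the first expression is at least $c(1+|\hat t|)$. This gives the graph property and \eqref{ole}.

By Lemma \ref{field}, $|w_x|\le C\La^2/\tau^2$ on $\Gamma'$. The constants here depend only on the model equation, and this determines $C_0$. Next, $\sigma'=(S+1+o(1))\La$, which has the required size. By part (b) and \eqref{ole}, the integral in \eqref{stretch} is at least $(S-1)\La-C|\log\ell'|$, and this exceeds $(1-\ep)\sigma'$. The conditions at time $t_b'$ follow from the formula for $\mathcal C_{-S}$ and from part (d).

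\emph{Condition (C2).} The arc $\Gamma'$ is $\de^c$-close to $Q$, so it lies well inside the region where $T=0$.

Consider now $Q'$. At time $t'_c$, the horizontal velocities of $P'$ and of the fold differ from that of $Q^*$ by $\preceq\de/\tau$. Hence $Z_{Q'}-z_f\preceq\de/\tau$. By part (a) and \eqref{caustic},
\[
\pm\mathcal Y^*/d_0=\La/m+O(1)
\]
on the box of (C2) about $Q'$.

Follow a point of this box backward in time. By Proposition \ref{late}, on $[t_a,t_1]$ it stays within $\preceq a\de$ of a trajectory of $\bu^*$. At time $t_d$ the latter satisfies $\pm(z-h^*)/d_0=\La/m+O(1)$ and $|x-X_P|\le\de^c$. We compare it with the trajectory of $\mathcal L$ having the same coordinates at time $t_d$. By \eqref{pert} and the proof of Lemma \ref{trans}(c), the two stay $\de^c$-close in the variables $(x,\tilde\zeta/r')$. So at time $t_b$ the point is in the tube, with $\pm\zeta/r'=\La/m+O(1)$. This lies in the gap of $\Theta$, and away from the older layers. Therefore $T=0$ at this point.

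\emph{Condition (C3).} We have just seen that $Q'$ comes from the tube. So Lemma \ref{early} applies to $Q'$ and to all trajectories in $\operatorname{supp}T$. They are nonresonant, and Proposition \ref{late} gives $\int_{t_a}^{t_1}|w_x-w_x^*|\,dt\preceq a$ along them. Those from the tube remain close to $\Gamma_t$, and the others remain $\de^c$-close to the old trajectories in $\operatorname{supp}T^0$. Their excess with respect to $\max(\la,\la_1)$ is thus at most $1-\ell/2$.

It remains to follow $P'$ backward from $t_b'$. On $s_0\le s\le-S$ we have $|w_x|\le C\La^2/\tau^2$.

On $-\tau^{-1/2}\le s\le s_0$, assume that $dy/ds$ stays within $1/4$ of its value at $s_0$. Since $m$ is odd, $q\le-c|s|^{m-2}$ there. By part (d) and \eqref{caustic}, it follows that $\tilde\xi\ge2+c|s|^m$. By \eqref{tail}, the layer then changes $\nu$ by $o(1)$ in total. The variation of $\bu^r$ changes $\nu$ and $dy/ds$ by $\preceq\tau^{1/2}$. So the assumption persists. Using \eqref{tail} again, we get
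\[
|w_x|\le(|t-t_c|+\tau)^{-2}
\]
on this interval. Also $P'-Q^*\preceq\de/\tau\preceq\de^{0.96}$ there.

On $t_a\le t\le t_c-\tau^{1/2}$, assume that $|P'-Q^*|\le\de^{0.9}$. Suppose that a core particle of $\Gamma^*$ is within $2\de^{0.9}$ of $Q^*$ horizontally at time $t$. Either $|t-t(\ga)|\ge\tau^{1/2}/2$, or $|t(\ga)-t_c|\ge\tau^{1/2}/2$. In the second case $|D^*(\ga)|\succeq\tau^{m/2}\asymp\de^{1/2}$, since $q$ is bounded. By \eqref{core}, in both cases $|t-t(\ga)|\succeq\de^{1/4}$, and the relative velocity is $\succeq\de^{1/4}$. There are at most two such passages, because the relative acceleration is close to $-g$. Hence along $P'$
\[
\int\mu\,dt\preceq\de^{0.65},\qquad\int|\bu-\bu^r|_*\,dt\preceq\de^{1.07}.
\]
So the assumption persists, and $\int|w_x-w_x^r|\,dt\preceq\de^{0.07}$.

Before $t_a$, the particle $P'$ is $\de^c$-close to $Q$, by Lemma \ref{stab}(b). Its excess up to the time $t_c-\tau^{1/2}$ is therefore at most $1-\ell+\de^c$.

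Let $\la_2=1+(|t-t_c|+\tau)^{-1}$, raised to $C\La/\tau$ on $s_0\le s\le-S$, with transitions of duration $\tau/\La$. Its cost is at most $4|\log\tau|+O(\log\La)$. The weight $\max(\la,\la_1,\la_2)$ has cost at most $4C_0|\log\ell'|$, and it satisfies (C3).
\end{proof}

\section{Blowup of smooth solutions to the viscous primitive equations}\label{S-7}

It remains to satisfy the hypotheses of Proposition \ref{step} at every stage. Consider a continuous family of configurations, indexed by a compact set $\mathcal K\subset\R^{m-2}$. We call it \emph{essential} if, for every continuous map $f:\mathcal K\to\{|\beta|\le\eta\}$, the defect equals $f$ at some point of $\mathcal K$. In particular $\mathcal K$ is then nonempty. By Brouwer's theorem, the initial configurations of a fixed small scale, indexed by their defect, form an essential family.

\begin{proposition}\label{top}
Given an essential family, let $\mathcal K'\subset\mathcal K$ be the set where $q\in\mathcal U$ and $|\beta'|\le\eta$. Then the new configurations form an essential family indexed by $\mathcal K'$.
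\end{proposition}

\begin{proof}
All the choices in sections \ref{S-5} and \ref{S-6} depend continuously on the configuration. So $q$, $\mathcal A$ and $E=\beta-\mathcal Aq$ are continuous on $\mathcal K$. Likewise $\beta'$, $\mathcal A'$ and $E'=\mathcal N(q)-\mathcal A'\beta'$ are continuous on the compact set $\{q\in\mathcal U\}$. In particular $\mathcal K'$ is compact.

Let $f':\mathcal K'\to\{|\beta|\le\eta\}$ be continuous. By Tietze's theorem, extend $f',\mathcal A',E'$ continuously to $\mathcal K$ without increasing their suprema, taking zero if the domain is empty. By \eqref{A} and \eqref{Ap}, the map
\[
f=E+\mathcal A\,\mathcal N^{-1}(\mathcal A'f'+E')
\]
is well defined and continuous on $\mathcal K$, and $|f|\le\eta$. At a point where $\beta=f$, we get $q=\mathcal N^{-1}(\mathcal A'f'+E')\in\mathcal U$. Consequently $\mathcal A'\beta'=\mathcal A'f'$, and so $\beta'=f'$. This point belongs to $\mathcal K'$.
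\end{proof}

\begin{theorem}\label{main}
Let $\nu_H,\nu_3,H,L>0$ and $R=\kappa_H=\kappa_3=0$. There are $C^\infty$ initial data, independent of $y$, with $v_0=0$ and with $T_0$ supported away from the boundary, such that the smooth solution of \eqref{EQ-1}--\eqref{BC} has a finite maximal time of existence $t_*$. More precisely,
\[
\sup_{t<t_*}\big(\|u\|_{C^1}+\|w\|_{L^\infty}+\|T\|_{C^{1/3}}\big)<\infty,
\]
whereas
\[
\limsup_{t\to t_*}\|T(t)\|_{C^{1/2}}=\limsup_{t\to t_*}\|T(t)\|_{H^2}=\infty,\qquad\int_0^{t_*}\|w_x\|_{L^\infty}\,dt=\infty .
\]
\end{theorem}

\begin{proof}
Starting from the initial configurations, Proposition \ref{top} yields nonempty compact sets $\mathcal K_0\supset\mathcal K_1\supset\cdots$. A point of their intersection determines an infinite sequence of configurations, with exact solutions $(\psi^n,T^n)$. We attach the index $n$ to their parameters. By \eqref{delta},
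\[
\ell_{n+1}\le\de_n^{1/2},\qquad\de_n\le\exp(-|\log\ell_n|^{9/8}).
\]
The times $t_{c,n}$ increase by $(1+o(1))\tau_n$ at each step. So they converge to some $t_*\le\eta$, and $t_*<t_{c,n}+\ell_n$ for every $n$. Also $t_{b,n}\to t_*$.

For $n\ge1$ the initial velocity does not change. By \eqref{seed},
\[
\|T^{n+1}(0)-T^n(0)\|_{C^k}\le C_k\,\de_n^{0.4}\,\ell_n^{-C_2k},
\]
which is summable for every $k$. Hence the initial data converge in $C^\infty$. The limiting temperature is supported near the heights $z_1$ and $z_2$.

By Lemmas \ref{ref} and \ref{early}, the difference of consecutive solutions is at most $\de_n^{0.4}$ in $C^5$ on $[0,t_{b,n}]$. So the solutions converge to a classical solution on $[0,t_*)$. By Lemmas \ref{stab}(a) and \ref{local}, it is the smooth solution with the limiting data. The bounds on $u$ and $w$ follow from (C1). By \eqref{incr}, on $[0,t_*]$ we have
\[
\|T^{n+1}-T^n\|_{L^\infty}\le\de_n^{0.4},\qquad\|T^{n+1}-T^n\|_{C^{1/3}}\le\de_n^{0.05}.
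\]
This gives the bound on $T$.

By Lemma \ref{trans}(c) and Proposition \ref{late}, at time $t_{d,n}<t_*$ the function $T^{n+1}$ varies by at least $\de_n^{0.43}$ between two points at distance at most $\de_n^{0.99}$. The later layers change $T$ by at most $2\de_{n+1}^{0.4}$, which is much smaller. Therefore
\[
\|T(t_{d,n})\|_{C^{1/2}}\ge\de_n^{-0.06}\longrightarrow\infty .
\]
Since $T$ depends on two space variables only, its $H^2$ norm is unbounded as well. Finally, $\nabla u$ and $w_z$ are bounded. If $\|w_x\|_{L^\infty}$ were integrable on $[0,t_*)$, then $\nabla T$ would be bounded, which it is not.
\end{proof}

\begin{remark}
The theorem shows that the thermal diffusion cannot be removed from the global $H^2$ theory of \cite{CT2,CLT1,CLT2}. The initial data are selected by infinitely many resonance conditions, and we make no claim that the blowup is stable. They are also not strictly stratified, so the result is consistent with the global stability proved in \cite{LW}.
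\end{remark}

\end{document}
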